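\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dH}{\dim_{\mathcal H}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Fix}{Fix}

\title[Locally conformally flat orbifolds in all dimensions]{On the classification of locally conformally flat orbifolds and ALE ends in all dimensions}
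\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove structure theorems for compact locally conformally flat orbifolds of positive scalar curvature, with no assumption on the limit set. Every such $n$-orbifold is finitely covered by the boundary of a regular neighborhood of an aspherical complex of dimension less than $n/2$ in $\R^{n+1}$, and its orbifold fundamental group determines it up to finite covers. If $n\geq5$ and the singularities are isolated, every free product decomposition of this group comes from a conformal connected sum. We also show that the isolated singular points of a compact, oriented, non-flat Kleinian orbifold occur in pairs when the limit set has dimension at most $2\lfloor n/4\rfloor$, and that this bound is optimal in every even dimension. This proves a conjecture of X.~Wang on the ends of ALE manifolds. As an application, we restrict the Gromov--Hausdorff limits of oriented manifolds in all dimensions.
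\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric is locally conformally flat (LCF) if it is conformal to the Euclidean metric near every point. By the work of Schoen and Yau \cite{SY}, LCF metrics of positive scalar curvature are governed by Kleinian groups. When a sequence of such metrics degenerates, orbifolds appear as limits and asymptotically locally Euclidean (ALE) manifolds appear as bubbles; see \cite{Aku}, \cite{TV}. Throughout, the dimension is $n\geq 3$.

\begin{definition}
Let $G$ be a discrete group of M\"obius transformations of $\Sp^n=\partial\HH^{n+1}$, with limit set $\Lambda=\Lambda(G)$ and domain of discontinuity $\Omega=\Omega(G)=\Sp^n\setminus\Lambda$. We call $\Omega/G$ a \textbf{Kleinian orbifold}. It is \textbf{flat} if $\Lambda$ is a single point. We write $\dH$ for Hausdorff dimension, with $\dH(\emptyset)=0$.
\end{definition}

\begin{definition}
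In an oriented space, an isolated orbifold point, an ALE end or a flat cone has an oriented link $\Sp^{n-1}/\Gamma$. It is \textbf{non-trivial} if $\Gamma\neq\{e\}$. Two of them form an \textbf{orientation-reversing conjugate pair} if there is an orientation-reversing isometry between their links.
\end{definition}

A compact connected LCF orbifold $M$ of positive scalar curvature is Kleinian, with $G\cong\pi_1^{orb}(M)$ and $\dH(\Lambda)<\frac{n-2}{2}$; see Proposition \ref{p:klein}. Building on Izeki \cite{Iz1} and on Ricci flow \cite{KL}, \cite{CTZ}, Wang \cite[Theorem 1.6]{W} proved the following when the singularities are isolated and $\dH(\Lambda)<1$:
\begin{itemize}
\item some finite cover of $M$ is $\Sp^n$ or a connected sum of copies of $\Sp^1\times\Sp^{n-1}$;
\item for $n=3,4$, the orbifold $M$ itself is a conformal connected sum of quotients of $\Sp^n$ and $\Sp^{n-1}\times\R$;
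\item for oriented $M$, the singular points form orientation-reversing conjugate pairs.
\end{itemize}
The hypothesis $\dH(\Lambda)<1$ is automatic for $n\leq4$. For $n\geq5$ it already fails for the product of a closed hyperbolic surface with $\Sp^{n-2}$. Our purpose is to prove versions of all three statements without it.

\subsection{Orbifold results}

We begin with the classification up to finite covers. Here the singularities need not be isolated.

\begin{theorem}\label{t:cover}
Let $M^n$ be a compact LCF orbifold with positive scalar curvature. Then some finite cover of $M$ is diffeomorphic to the boundary of a smooth regular neighborhood of a finite aspherical complex $K\subset\R^{n+1}$ with
\[
\dim K\leq\dH(\Lambda)+1<\frac n2 .
\]
Two such $n$-orbifolds have diffeomorphic finite covers if and only if their orbifold fundamental groups have isomorphic subgroups of finite index.
\end{theorem}

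If $\dH(\Lambda)<1$, then $K$ is a graph, and we recover the theorem of Izeki and Wang.

In the absence of torsion no cover is needed. Let $\xi(M)\in\widetilde{KO}(BG)$ be the class of the flat vector bundle given by the holonomy $G\to\mathrm O(n+1,1)$.

\begin{theorem}\label{t:torsionfree}
Let $M$ and $M'$ be closed LCF $n$-manifolds with positive scalar curvature and torsion-free fundamental groups. They are diffeomorphic if and only if some isomorphism $\pi_1(M)\to\pi_1(M')$ pulls $\xi(M')$ back to $\xi(M)$.

In particular, each dimension and fundamental group allow only finitely many diffeomorphism types. If $n\leq8$ and $M$, $M'$ are homotopy equivalent, then they are diffeomorphic.
\end{theorem}

We prove Theorems \ref{t:cover} and \ref{t:torsionfree} in Section \ref{s:cover}.

\begin{remark}
The starting point is a handle decomposition of $\HH^{n+1}/G$. It comes from the Patterson--Sullivan potential, which Connell, McReynolds and S.~Wang \cite{CMW} used as a Morse function to bound cohomological dimension. We combine it with the theory of stable thickenings \cite{Wall} and with Sullivan's argument for virtual stable parallelizability \cite{Su2}. The finiteness of the tangential homotopy types is due to Belegradek \cite{Bel}. The closest recent work for $n\geq5$ is that of Deng \cite{Den}, which bounds the macroscopic dimension and finds a non-zero higher homotopy group. For groups of critical exponent less than one, see also \cite{LW}.
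\end{remark}

We turn to connected sums, using Izeki's notion as in \cite{W}.

\begin{definition}
An LCF orbifold $M$ is a \textbf{conformal connected sum} of $M_1$ and $M_2$ if the following holds. A smooth sphere in the regular part cuts $M$ into two pieces. It develops to an embedded sphere which cuts $\Sp^n$ into two smooth balls. Closing up each piece with the ball on the opposite side gives the LCF orbifolds $M_1$ and $M_2$.
\end{definition}

\begin{theorem}\label{t:kneser}
Let $M^n=\Omega/G$, $n\geq5$, be a compact LCF orbifold with positive scalar curvature and at most isolated singularities. If $G=G_1*G_2$, then $M$ is a conformal connected sum of $\Omega(G_1)/G_1$ and $\Omega(G_2)/G_2$. Both summands are compact, have at most isolated singularities, and carry conformal metrics of positive scalar curvature.
\end{theorem}

This is the analogue of Kneser's conjecture for $3$-manifolds. For general smooth manifolds of high dimension, Cappell \cite{Cap} showed that a splitting exists when the group has no $2$-torsion, and that it can fail to exist otherwise. Theorem \ref{t:kneser} tells us exactly when the low-dimensional decomposition persists.

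\begin{corollary}\label{c:sum}
For $M$ as in Theorem \ref{t:kneser}, the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $M$ is an iterated conformal connected sum of compact isometric quotients of $\Sp^n$ and $\Sp^{n-1}\times\R$;
\item $\pi_1^{orb}(M)$ is virtually free;
\item $\Lambda$ is totally disconnected.
\end{enumerate}
In particular, {\rm(a)} holds whenever $\dH(\Lambda)<1$.
\end{corollary}

Theorem \ref{t:kneser} and Corollary \ref{c:sum} are proved in Sections \ref{s:torsion} and \ref{s:sum}.

\begin{remark}
We do not determine which groups $G$ occur. Also, when a non-elementary, freely indecomposable factor of $G$ has torsion, we classify the corresponding summand only up to finite covers.
\end{remark}

The pairing of singular points holds beyond positive scalar curvature, and we find its exact range. Only even $n$ matters. For odd $n$ the only possible group at an isolated singularity is $\{\pm I\}$, which reverses orientation.

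\begin{theorem}\label{t:pairs}
Let $n\geq4$ be even, and let $M=\Omega/G$ be a compact, oriented, non-flat Kleinian $n$-orbifold with isolated singularities. If
\[
\dH(\Lambda)\leq 2\lfloor n/4\rfloor ,
\]
then the singular points of $M$ can be partitioned into orientation-reversing conjugate pairs. This applies in particular when $M$ has positive scalar curvature.

The bound is optimal. For every even $n\geq4$ and every $\epsilon>0$, there is such an orbifold with $\dH(\Lambda)<2\lfloor n/4\rfloor+\epsilon$ and an odd number of singular points.
\end{theorem}

The two halves of Theorem \ref{t:pairs} are proved in Sections \ref{s:pairs} and \ref{s:examples}.

\subsection{ALE results}

An \textbf{ALE manifold} is a complete non-compact manifold with finitely many ends, each of the form $(\R^n\setminus B)/\Gamma$ with $\partial^m(g_{ij}-\delta_{ij})=O(r^{-\tau-|m|})$ for some $\tau>0$ and all $m$. Here $B$ is a ball and $\Gamma\subset\mathrm O(n)$ is a finite group acting freely on $\Sp^{n-1}$. The next theorem is \cite[Conjecture 4.7]{W}; the cases $n=3,4$ are proved there.

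\begin{theorem}\label{t:ale}
Let $N^n$ be an oriented LCF ALE manifold with nonnegative scalar curvature. Then its non-trivial ends can be partitioned into orientation-reversing conjugate pairs. In particular, if $N$ has one end, that end is asymptotically Euclidean.
\end{theorem}

We prove Theorem \ref{t:ale} in Section \ref{s:ale}.

\begin{remark}
The idea of matching the two fixed points of an isotropy group is taken from \cite[Theorem 4.2]{W}, which assumes that $\dH(\Lambda)<\frac{n-2}2$ and that $G$ has no parabolic elements. Under positive scalar curvature, parabolic elements are in fact excluded by a theorem of Izeki \cite{Iz2}. We combine this observation with a different analysis of the elements which exchange the two fixed points, and this gives the optimal range.
\end{remark}

A \textbf{multifold} is a finite union of compact Riemannian orbifolds with isolated singularities, glued at finitely many points. These spaces compactify the moduli spaces studied in \cite{Aku}, \cite{TV}. The following extends \cite[Theorem 1.14]{W} from $n=3,4$ to all dimensions.

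\begin{theorem}\label{t:limit}
Let closed, oriented LCF $n$-manifolds of positive scalar curvature converge to a multifold $M_\infty$ in the Gromov--Hausdorff sense, and smoothly away from a finite set. Then, at each point of $M_\infty$, the non-trivial cones of the tangent cone can be partitioned into orientation-reversing conjugate pairs. In particular, if $M_\infty$ is an orbifold, then it is a manifold.
\end{theorem}

The proof, in Section \ref{s:limit}, does not use the bubble tree.

\section{Preliminaries}

\subsection{Kleinian structure}

We use the Liouville theorem of Schoen and Yau in its final form.

\begin{theorem}[\cite{SY}, \cite{LUY}, \cite{CL}]\label{t:SY}
Let $N$ be a complete LCF manifold with nonnegative scalar curvature. Then the developing map $\tilde N\to\Sp^n$ is injective, and the boundary of its image has zero Newtonian capacity.
\end{theorem}

A closed set of zero capacity does not separate, so this boundary is the whole complement of the image.

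A discrete group $G$ is \textbf{convex cocompact} if $(\HH^{n+1}\cup\Omega)/G$ is compact. Equivalently, $G$ is finitely generated and its orbit maps are quasi-isometric embeddings. Such a group is word hyperbolic with boundary $\Lambda$ and has no parabolic elements. Its critical exponent equals $\dH(\Lambda)$ \cite{Su1}. By Selberg's lemma it has a torsion-free normal subgroup of finite index. The next proposition collects known results.

\begin{proposition}\label{p:klein}
\begin{enumerate}[\rm(a)]
\item If $\Omega/G$ is compact and not flat, and $\dH(\Lambda)\leq n/2$, then $G$ is convex cocompact.
\item A compact LCF orbifold $M$ with positive scalar curvature is conformal to $\Omega/G$, where $G\cong\pi_1^{orb}(M)$ is convex cocompact and $\dH(\Lambda)<\frac{n-2}2$. Conversely, for every convex cocompact $G$ with this bound, $\Omega/G$ has a conformal metric of positive scalar curvature.
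\end{enumerate}
\end{proposition}

\begin{proof}
(a) This is clear if $\Lambda$ has zero or two points, so let $G$ be non-elementary. Since $\dH(\Lambda)<n-1$, the set $\Omega$ is connected. Hence $G$ is finitely generated, and we may assume that it is torsion-free. By Chang, Qing and Yang \cite{CQY}, a non-elementary group with $\Omega/G$ compact and $\dH(\Lambda)<n$ is geometrically finite. A cusp of rank less than $n$ would make $\Omega/G$ non-compact \cite{Bow}. A cusp of rank $n$ would make the critical exponent, and hence $\dH(\Lambda)$, strictly larger than $n/2$; this is Beardon's inequality, see \cite{DOP}. So there are no cusps. Compare \cite{Iz2}.

(b) Local conformal maps are M\"obius transformations, so $M$ is modeled on the M\"obius geometry of $\Sp^n$. Every such orbifold is good \cite[Proposition 13.3.2]{Thu}. By Theorem \ref{t:SY}, its universal cover is a dense open subset of $\Sp^n$, on which $G=\pi_1^{orb}(M)$ acts properly. Thus $M$ is compact and dense in $\Omega/G$, so $M=\Omega/G$. It is not flat, because its scalar curvature is positive. Applying \cite[Theorem 4.7]{SY} to a finite manifold cover gives $\dH(\Lambda)\leq\frac{n-2}2$, so $G$ is convex cocompact by (a).

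For non-elementary $G$, Nayatani \cite{Nay} constructs an invariant conformal metric on $\Omega$ whose scalar curvature has the sign of $\frac{n-2}2-\dH(\Lambda)$. This gives the strict inequality and the converse. For elementary $G$, use the sphere or the cylinder.
\end{proof}

\subsection{Cores and handle decompositions}

The index estimate below is that of \cite{CMW}. We need an equivariant version which keeps track of the boundary.

\begin{proposition}\label{p:core}
Let $G$ be convex cocompact with $\Omega\neq\emptyset$. Put $\delta=\dH(\Lambda)$ and $k=\lfloor\delta\rfloor+1$. Then $\HH^{n+1}$ is exhausted by $G$-invariant, cocompact, convex domains $C$ with smooth boundary such that:
\begin{enumerate}[\rm(a)]
\item $(\HH^{n+1}\cup\Omega)\setminus\inte C$ is an equivariant collar $\Omega\times[0,1]$;
\item $C$ carries an invariant Morse function, with $\partial C$ as its regular top level, all of whose critical points have index at most $k$.
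\end{enumerate}
\end{proposition}

\begin{proof}
Let $G$ be non-elementary, and let $\mu$ be its Patterson--Sullivan measure \cite{Su1}. In the ball model, the Busemann functions are given by $e^{-b_\zeta(x)}=(1-|x|^2)/|x-\zeta|^2$, and
\[
u(x)=\int_\Lambda e^{-\delta b_\zeta(x)}\,d\mu(\zeta)
\]
is $G$-invariant. The function $u^{1/\delta}$ is $1-|x|^2$ times a smooth positive function on $\HH^{n+1}\cup\Omega$. By cocompactness, $C=\{u\geq\epsilon\}$ is connected and satisfies (a) for all small $\epsilon>0$.

Let $g_{\HH}$ be the hyperbolic metric. From $\nabla^2b_\zeta=g_{\HH}-db_\zeta\otimes db_\zeta$ we get
\begin{equation}\label{e:hess}
\nabla^2(-u)=\delta\int_\Lambda\big(g_{\HH}-(\delta+1)\,db_\zeta\otimes db_\zeta\big)e^{-\delta b_\zeta}\,d\mu(\zeta).
\end{equation}
For small $\epsilon$, the points of $\partial C$ are far from the convex hull of $\Lambda$. There the unit covectors $db_\zeta$, $\zeta\in\Lambda$, are close to each other, and hence to $-du/|du|$. So \eqref{e:hess} is positive definite on $T\partial C$, and $C$ is convex.

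The trace of \eqref{e:hess} on any $(k+1)$-plane is at least $\delta(k-\delta)u>0$. Hence $\nabla^2(-u)$ has at most $k$ nonpositive eigenvalues at each point, and this condition is open in the $C^2$ topology. Let $G_0$ be a torsion-free normal subgroup of finite index. On $C/G_0$, Morse functions are dense among the $G/G_0$-invariant functions \cite{Was}. A small invariant perturbation of $-u$, supported away from $\partial C$, gives (b).

If $G$ is elementary, it preserves a point or acts cocompactly on a line. Replace $-u$ by the hyperbolic cosine of the distance to that point or line. Its Hessian has at most one nonpositive eigenvalue, and the same argument applies.
\end{proof}

We call these domains \textbf{smooth cores}. They are contractible and equivariantly diffeomorphic to each other, and $\partial C/G\cong\Omega/G$.

Let $\psi_t$ be the downward gradient flow of the Morse function. The \textbf{spine} $\bigcap_{t\geq0}\psi_t(C)$ is closed and invariant. It is the union of the descending manifolds, which have dimension at most $k$. Every invariant neighborhood of the spine contains $\psi_t(C)$ for large $t$, and $\psi_t(C)$ again satisfies (a).

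If $\delta<\frac{n-2}2$, then
\begin{equation}\label{e:range}
2k<n .
\end{equation}
In that case $C$ is built from a collar of $\partial C$ with handles of index at least $n+1-k\geq3$. Hence $\partial C$ is connected and simply connected.

\subsection{Cutting and capping}

The following construction underlies conformal connected sums, and we will also use it to compactify ends.

\begin{lemma}\label{l:cap}
Let $W\subset\Omega/G$ be a compact connected domain with smooth boundary in the regular part. Suppose that each component of the preimage of $\partial W$ is a sphere which cuts $\Sp^n$ into two balls. Let $U$ be a component of the preimage of $W$, with stabilizer $H$. For each boundary sphere $S$ of $U$, let $D_S$ be the closed ball bounded by $S$ on the side opposite to $U$.

Then $\hat U=U\cup\bigcup_SD_S$ is an open subset of $\Omega(H)$. The quotient $\hat U/H$ is the compact orbifold obtained by attaching a cap $D_S/H_S$ to each boundary component of $W$. If $\dH(\Lambda(H))<n-1$, then $\hat U=\Omega(H)$.
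\end{lemma}

\begin{proof}
If $S\neq S'$, then $S'$ misses $D_S$ and $S$ misses $D_{S'}$. So the connected set $D_S$ misses $D_{S'}$. Each $U\cup D_S$ contains a neighborhood of $D_S$. Hence $\hat U$ is open, and the balls $D_S$ form a locally finite family in it. The group $H$ acts properly on $U$, and the stabilizers $H_S$ are finite, so $H$ acts properly on $\hat U$. This proves the first two claims. In the last case $\Omega(H)/H$ is connected, and $\hat U/H$ is a compact open subset of it.
\end{proof}

\begin{lemma}\label{l:neck}
Let $\mathcal A=\{\frac12<|x|<2\}\subset\R^n$, and let the finite group $\Gamma\subset\mathrm O(n)$ act freely on it. Let $N_i$ be complete LCF manifolds with nonnegative scalar curvature. Suppose that they contain copies of $\mathcal A/\Gamma$ on which the metrics, after scaling, converge smoothly to the flat metric.

For large $i$, let $S\subset\tilde N_i\subset\Sp^n$ be a component of the preimage of $\Sp^{n-1}/\Gamma$. Then, in suitable M\"obius coordinates, $S$ is a radial graph over the unit sphere and its stabilizer is the linear group $\Gamma$. In particular, each cap of $S$ is a cone with link $\Sp^{n-1}/\Gamma$.
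\end{lemma}

\begin{proof}
Lifting $\mathcal A\to N_i$ gives conformal immersions $\phi_i:\mathcal A\to\Sp^n$, equivariant under representations $\rho_i$ of $\Gamma$. Up to a M\"obius transformation, $\phi_i$ is obtained by integrating the flat normal Cartan connection, whose coefficients depend on two derivatives of the metric. So we can normalize $\phi_i$ to converge to the inclusion, smoothly on compact sets. Then $\rho_i$ converges to the linear representation.

Nearby representations of a finite group in a Lie group are conjugate by an element near the identity. We may therefore assume that $\rho_i$ is the linear representation. For large $i$, the map $\phi_i$ embeds $\Sp^{n-1}$ as a radial graph $S$. The stabilizer of $S$ is the deck group of $S\to\Sp^{n-1}/\Gamma$, which is $\rho_i(\Gamma)$.
\end{proof}

\section{Orbifold points and ALE ends}

\subsection{Fixed sets and the pairing}\label{s:pairs}

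For $g\in G$ of finite order, the fixed set $\Fix(g)\subset\HH^{n+1}$ is a non-empty totally geodesic subspace. Its ideal boundary $\partial\Fix(g)$ is the fixed set of $g$ in $\Sp^n$. Let $Z(g)$ be the centralizer of $g$ in $G$.

\begin{lemma}\label{l:fix}
Let $G$ be convex cocompact, and let $g\neq e$ have finite order. Then
\[
\partial\Fix(g)\cap\Lambda=\Lambda(Z(g)).
\]
If $\Omega/G$ has at most isolated singularities, then $\dim\Fix(g)\leq1$ or $\partial\Fix(g)\subset\Lambda$.
\end{lemma}

\begin{proof}
The inclusion $\supset$ holds because $Z(g)$ preserves $\Fix(g)$. Conversely, let $x_j$ tend to $\zeta\in\Lambda$ along a ray in $\Fix(g)$. By convex cocompactness, $x_j=h_jy_j$ with $h_j\in G$ and $y_j$ bounded. Since $h_j^{-1}gh_j$ fixes $y_j$, it takes only finitely many values. We may assume that it is constant. Then $h_jh_1^{-1}\in Z(g)$, and these elements move the bounded sequence $h_1y_j$ to $x_j$. Hence $\zeta\in\Lambda(Z(g))$.

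For the last claim, a fixed sphere of positive dimension which meets $\Omega$ produces non-isolated singularities.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{t:pairs}]
By Proposition \ref{p:klein}, $G$ is convex cocompact. Since $\Omega$ is connected and $M$ is oriented, $G$ preserves orientation.

Let $s\in\Omega$ have stabilizer $\Gamma\neq\{e\}$. This finite group fixes a point of $\HH^{n+1}$. So it fixes pointwise a line $\ell$ from $s$ to some $s^*\in\Sp^n$. The singularity is isolated, so $\Fix(g)=\ell$ for all $g\in\Gamma\setminus\{e\}$. The stabilizer $\hat\Gamma$ of $\ell$ contains $\Gamma$ with index at most two, and it contains $Z(g)$. Thus $Z(g)$ is finite, and Lemma \ref{l:fix} gives $s^*\in\Omega$.

The same construction at $s^*$ yields the same line, so the stabilizer of $s^*$ is also $\Gamma$. Hence $s\mapsto s^*$ induces an involution on the singular set of $M$. A reflection in a hyperplane orthogonal to $\ell$ commutes with $\Gamma$ and exchanges $s$ with $s^*$. So the two links are related by an orientation-reversing isometry. We are done if the involution has no fixed point.

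Suppose that $s^*\in Gs$. An element taking $s$ to $s^*$ normalizes $\Gamma$, so it preserves $\ell$, and $\hat\Gamma\neq\Gamma$. Center the ball model at a point of $\ell$ fixed by $\hat\Gamma$, and write $\R^{n+1}=\R\oplus\R^n$ with $\ell$ in the first factor. The elements of $\Gamma$ have the form $(1,A)$. Those of $\hat\Gamma\setminus\Gamma$ have the form $(-1,U)$ with $\det U=-1$.

Since $n$ is even, each such $U$ has the eigenvalue $1$. Now $U^2\in\Gamma$, and $\Gamma$ acts freely on $\Sp^{n-1}$, so $U^2=I$. Moreover the $(+1)$-eigenspace of $U$ has odd dimension.

Take $A\in\Gamma\setminus\{I\}$. The $(-1)$-eigenspaces of the involutions $U$ and $UA$ intersect trivially, because $A=U\cdot UA$ fixes their intersection. So one of them has dimension at most $n/2$. After renaming, the $(+1)$-eigenspace $E$ of $U$ has odd dimension $p\geq n/2$. Thus
\[
p-1\geq2\lfloor n/4\rfloor\geq2 .
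\]
By Lemma \ref{l:fix}, the unit sphere $\Sp^{p-1}$ of $E$ lies in $\Lambda$. This is a contradiction if $\dH(\Lambda)<2\lfloor n/4\rfloor$, which covers the case of positive scalar curvature.

In the remaining case, the topological and Hausdorff dimensions of $\Lambda$ both equal $p-1=2\lfloor n/4\rfloor$. When these two dimensions agree, the limit set of a non-elementary geometrically finite group is a round sphere \cite[Theorem 1.3]{Kap}. So $\Lambda$ is the unit sphere of $E$. Then $A$ preserves $E$ and commutes with $U$. From $(UA)^2=I$ we get $A^2=I$, and therefore $A=-I$. Now $(-1,-U)\in G$ fixes the unit sphere of $E^\perp\subset\R^n$, which lies in $\Omega$. Hence $n-p\leq1$, and this forces $n=4$ and $\Lambda=\Sp^2$.

In this last case $\Omega$ is conformal to $\HH^3\times\Sp^1$, and $G\subset\operatorname{Isom}(\HH^3)\times\mathrm O(2)$. For $y\in\HH^3$, the finite group $G_y$ acts faithfully on $\{y\}\times\Sp^1$, because the singularities are isolated. So the fiber $\Sp^1/G_y$ of $M\to\HH^3/G$ contains either no singular point or exactly two, each with group $\{\pm I\}$. Two such points form an orientation-reversing conjugate pair, and we pair the singular points fiber by fiber.
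\end{proof}

\subsection{Examples with an odd number of orbifold points}\label{s:examples}

The next two examples complete the proof of Theorem \ref{t:pairs}. Write $n=2m$ and $\omega=e^{2\pi i/3}$. The bound $2\lfloor n/4\rfloor$ equals $m$ when $m$ is even, and $m-1$ when $m$ is odd.

\begin{example}[$m$ even]
Fix $\alpha>m$. The group $\Pi=\Z[\omega]^m\rtimes\langle\omega\rangle$ acts on $\CC^m=\R^n$. The quotient is compact and oriented, and it has $3^m$ isolated singular points.

Choose points $p_+,p_-$ in distinct free orbits, and let $B_\pm$ be the balls of small radius $r$ around them. Let $\gamma$ be the inversion in $\partial B_-$, followed by an orientation-reversing Euclidean isometry taking $B_-$ to $B_+$. By the Klein combination theorem, $G=\Pi*\langle\gamma\rangle$ is discrete and
\[
\Omega/G\cong(\CC^m/\Pi)\,\#\,(\Sp^1\times\Sp^{n-1}).
\]
This is a compact, oriented, non-flat Kleinian orbifold with $3^m$ singular points.

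Call the $\Pi$-translates of $B_\pm$ the balls of generation $0$. The balls of generation $j+1$ are the $\Pi$-translates of the balls $\gamma^{\pm1}B$, where $B$ has generation $j$ and lies outside $B_\mp$. Each generation covers $\Lambda$, apart from the countable orbit of $\infty$. Let $\sigma_j$ be the larger of the two sums $\sum(\operatorname{diam}B)^\alpha$ over the balls of generation $j$ in $B_+$ and in $B_-$. Since $|(\gamma^{\pm1})'(x)|=r^2/|x-p_\mp|^2$, we have
\[
\sigma_{j+1}\leq q\,\sigma_j,\qquad q=\max_\pm\sum_{B\neq B_\pm}\Big(\frac r{\operatorname{dist}(p_\pm,B)}\Big)^{2\alpha},
\]
where $B$ runs over generation $0$. The sum converges because $2\alpha>n$, and $q=O(r^{2\alpha})$. For small $r$ we get $\sigma_j\to0$, and so $\dH(\Lambda)\leq\alpha$.
\end{example}

\begin{example}[$m\geq3$ odd]
Fix $\alpha>m-1$. Realize $\HH^{n+1}$ as the unit ball of $\R\oplus\CC^m$, with center $o$. The maps
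\[
a(t,z)=(-t,\bar z),\qquad c(t,z)=(t,\omega z)
\]
preserve orientation and generate a dihedral group $D$ of order $6$. We have $\Fix(a)=\HH^m$. Let $L\subset\mathrm{SO}_0(m,1)$ be a torsion-free cocompact lattice, acting on $\HH^{n+1}$ by the standard extension from $\Fix(a)$. It commutes with $a$. Put $L_i=c^iLc^{-i}$ for $i=0,1,2$.

Non-zero vectors in two different subspaces $\omega^i\R^m$ make an angle of at least $\pi/3$. So for a reduced word $w=l_1\cdots l_r$ in $L_0*L_1*L_2$, the broken geodesic through $o,l_1o,l_1l_2o,\dots,wo$ has all angles at least $\pi/3$. There is a universal constant $b>0$ such that
\begin{equation}\label{e:broken}
d(o,wo)\geq\sum_{j=1}^r\big(d(o,l_jo)-b\big)
\end{equation}
whenever all the segments have length at least $2b$. The Poincar\'e series of $L$ converges at $\alpha$, and $L$ is residually finite. After passing to a subgroup of finite index, we have $d(o,lo)\geq2b$ for all $l\in L\setminus\{e\}$, and
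\[
q=e^{\alpha b}\sum_{l\in L\setminus\{e\}}e^{-\alpha d(o,lo)}<\frac13 .
\]
By \eqref{e:broken}, the $L_i$ generate their free product $H$, and the orbit map of $H$ is a quasi-isometric embedding. The Poincar\'e series of $H$ at $\alpha$ is at most $\sum_r(3q)^r<\infty$. Hence
\[
G=H\rtimes D\cong D*_{\langle a\rangle}\big(\langle a\rangle\times L\big)
\]
is convex cocompact, and $\dH(\Lambda)\leq\alpha$.

Every non-trivial element of finite order in this amalgam is conjugate to $a$ or to $c$. The fixed sphere of $a$ is $\Lambda(L)\subset\Lambda$. The element $c$ fixes only one vertex of the Bass--Serre tree, so $Z(c)\subset D$. By Lemma \ref{l:fix}, its two fixed points $(\pm1,0)$ lie in $\Omega$. They are exchanged by $a$. Thus the compact oriented orbifold $\Omega/G$ has exactly one singular point.
\end{example}

\subsection{The ends of ALE manifolds}\label{s:ale}

The compactification used here is \cite[Theorem 3.9]{W}. We include a short proof based on capping.

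\begin{proof}[Proof of Theorem \ref{t:ale}]
We may assume that $n$ is even. By Theorem \ref{t:SY}, we regard $\tilde N$ as a subset of $\Sp^n$. Cut every end of $N$ along a distant coordinate sphere. This leaves a compact domain $W$ with $\pi_1(W)=\pi_1(N)$. By Lemmas \ref{l:neck} and \ref{l:cap}, capping $W$ gives a compact oriented LCF orbifold $\hat N$. Its singular points correspond to the non-trivial ends of $N$, and all the links have their orientations reversed.

Each lifted end lies in the ball $D_S$ bounded by its boundary sphere. So $N$ is conformally an open subset of $\hat N$. Its complement has zero capacity by Theorem \ref{t:SY}.

The first eigenfunction of the conformal Laplacian gives a conformal metric $\hat g$ on $\hat N$ whose scalar curvature is positive, zero or negative everywhere. Write the ALE metric as $g=v^{4/(n-2)}\hat g$. Then
\[
-\tfrac{4(n-1)}{n-2}\Delta_{\hat g}v+S(\hat g)v=S(g)v^{\frac{n+2}{n-2}}\geq0\quad\text{on }N,
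\]
where $S$ denotes scalar curvature. If $S(\hat g)\leq0$, then $v$ is positive and superharmonic off a closed set of zero capacity. It therefore extends to a superharmonic function on the compact space $\hat N$, and so it is constant. This is impossible, since $N$ is complete and non-compact. Hence $S(\hat g)>0$, and Theorem \ref{t:pairs} applies to $\hat N$.
\end{proof}

\begin{remark}
A conformal factor equal to $|x|^{-4}$ near each singular point turns the examples of Section \ref{s:examples} into oriented LCF ALE manifolds with an odd number of non-trivial ends. So the curvature assumption in Theorem \ref{t:ale} is needed in every even dimension.
\end{remark}

\section{The classification results}

We use the smooth $s$-cobordism theorem in its relative form. It says that a compact $h$-cobordism of dimension at least $6$ with zero Whitehead torsion is a product, and that a given product structure on its side boundary extends; see \cite{Mil}.

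\subsection{Finite covers and the proof of Theorems \ref{t:cover} and \ref{t:torsionfree}}\label{s:cover}

Let $M=\Omega/G$ have positive scalar curvature, with $G$ torsion-free. Let $C$ be a smooth core and put $X=C/G$. This is a compact aspherical manifold with boundary $M$, built from handles of index at most $k<n/2$. The hyperboloid model identifies the flat bundle with fiber $\R^{n+1,1}$ with $TX\oplus\R$. So $\xi(M)$ is the stable class of $TX$.

\begin{lemma}[compare \cite{Wall}]\label{l:embed}
Let $V$ be an $(n+1)$-manifold without boundary. If $f:X\to V$ is a map such that $f^*TV$ is stably isomorphic to $TX$, then $f$ is homotopic to an embedding.
\end{lemma}

\begin{proof}
The two bundles have rank $n+1>k$, and $X$ has the homotopy type of a $k$-complex. So they are isomorphic. Since $\partial X\neq\emptyset$, the immersion theorem for open manifolds \cite{Phi} shows that $f$ is homotopic to an immersion. By \eqref{e:range}, a generic small perturbation is an immersion which is injective on the compact spine. It is then an embedding on a neighborhood of the spine. We precompose it with $\psi_t$ for large $t$.
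\end{proof}

\begin{proof}[Proof of Theorem \ref{t:torsionfree}]
Let $X'=C'/G'$ be the corresponding manifold for $M'$. Suppose that an isomorphism $G\to G'$ pulls $\xi(M')$ back to $\xi(M)$.

If $n\leq4$, then $X$ and $X'$ have only handles of index $0$ and $1$. Such a manifold is determined by the rank of its fundamental group and by whether it is orientable. Orientability is detected by $w_1(\xi)$, so $M\cong M'$.

Let $n\geq5$. By Lemma \ref{l:embed}, the induced homotopy equivalence $X\to X'$ is homotopic to an embedding into the interior. It lifts to an equivariant embedding $C\subset\inte C'$. Put $W=C'\setminus\inte C$. Both $C$ and $C'$ are contractible, and their boundaries are connected and simply connected. So $W$ is simply connected by van Kampen's theorem, and $H_*(W,\partial C)=0$ by excision. By duality, $W/G$ is an $h$-cobordism from $M$ to $M'$. The Whitehead group of a torsion-free word hyperbolic group vanishes \cite{BLR}. Hence $M\cong M'$.

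For the converse, note that $X$ is built from $M$ with handles of index at least $n+1-k>k$. So the identity of $X$ is homotopic to a map into $M$. Restriction from $X$ to $M$ is therefore injective in every cohomology theory. Since $\xi(M)$ restricts to the stable class of $TM$, the isomorphism induced by a diffeomorphism $M\to M'$ pulls $\xi(M')$ back to $\xi(M)$.

For finiteness we argue as in \cite{Bel}. The real algebraic set $\operatorname{Hom}(G,\mathrm O(n+1,1))$ has finitely many path components, and the associated vector bundle is constant on each.

Finally let $n\leq8$, so that $k\leq3$. A stable vector bundle over a $3$-complex is determined by $w_1$ and $w_2$. A homotopy equivalence $M\to M'$ preserves Stiefel--Whitney classes. By the injectivity of restriction, it preserves $w_1(\xi)$ and $w_2(\xi)$, and hence $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cover}]
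By Proposition \ref{p:klein} and Selberg's lemma, we may assume that $G$ is torsion-free and preserves orientation. The complexification of the flat bundle $TX\oplus\R$ is a flat $\mathrm{SO}(n+2,\CC)$-bundle.

A flat principal bundle over a finite complex, with connected complex semisimple structure group, becomes trivial on a finite cover. This extension of the Deligne--Sullivan theorem is proved in \cite{CMP}; see also \cite{Su2}. Our bundle has the positive definite real form $TX\oplus i\R$, and $\mathrm{SO}(n+2)\to\mathrm{SO}(n+2,\CC)$ is a homotopy equivalence. So $\xi(M)=0$ after passing to a finite cover.

Now Lemma \ref{l:embed} embeds $X$ in $\R^{n+1}$. A manifold built from handles of index at most $k$ is a regular neighborhood of a complex $K$ of dimension at most $k$. Since $K\simeq X$ is aspherical, the first claim follows.

Suppose that the groups of $M$ and $M'$ have isomorphic subgroups of finite index. Passing to smaller subgroups, we make them torsion-free and make both classes $\xi$ vanish. The corresponding covers are diffeomorphic by Theorem \ref{t:torsionfree}. The converse is clear.
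\end{proof}

\subsection{The Whitehead torsion of a free splitting}\label{s:torsion}

When $G$ has torsion, $\Wh(G)$ need not vanish. We use convexity to show that the particular torsion we meet is zero.

For a $G$-space $A$, let $A^{\sing}$ be the set of points with non-trivial stabilizer. A \textbf{model} for $G$ is a proper cocompact $G$-CW complex in which every finite subgroup has a contractible fixed set. Smooth $G$-manifolds are given their smooth equivariant triangulations \cite{Ill}. For example, smooth cores are models.

Between two models $A$ and $B$ there is a $G$-map. It is unique up to $G$-homotopy and is a $G$-homotopy equivalence. It induces a chain equivalence
\[
C_*(A,A^{\sing})\to C_*(B,B^{\sing})
\]
of finite based free $\Z G$-complexes. We write $A\sim B$ if its torsion in $\Wh(G)$ is zero. This is an equivalence relation, and it is unchanged by equivariant subdivisions and collapses. Torsion is additive over filtrations. For these facts see \cite{Mil} and \cite[\S4]{Luck}.

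Let $G=G_1*G_2$ be convex cocompact, with $\Omega\neq\emptyset$ and both factors non-trivial. Each $G_i$ is a retract of $G$. So it is finitely generated and undistorted, and hence convex cocompact. Let $T$ be the Bass--Serre tree; its edge stabilizers are trivial. Choose smooth cores $C_i$ for $G_i$. For a vertex $v=gG_i$, put $G_v=gG_ig^{-1}$ and $C_v=gC_i$. Choose a smooth core $C$ for $G$ whose interior contains all the $C_v$.

Consider $G$-equivariant trees of spaces over $T$ whose vertex spaces are models for the $G_v$, and whose edge spaces are finite contractible complexes. These are models for $G$. By additivity and $\Wh(\{e\})=0$,
\begin{equation}\label{e:trees}
\text{two such trees of spaces are equivalent if their vertex spaces are equivalent.}
\end{equation}
Let $A$ be the one obtained from the disjoint union of the $C_v$ by attaching, equivariantly, a segment of length $1$ for each edge of $T$.

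\begin{proposition}\label{p:simple}
We have $A\sim C$.
\end{proposition}

\begin{proof}
We will cover a core by convex sets $P_v$ such that, for each point, the sets containing it are indexed by a subtree of $T$.

\textbf{Step 1: polyhedral cores.} Let $H$ be $G$ or some $G_v$. By a polyhedron we mean a locally finite intersection of half-spaces. Let $B$ be a closed convex set which is $H$-invariant and cocompact, and let $\kappa>0$. Then $B$ lies in an $H$-invariant polyhedron contained in the $\kappa$-neighborhood of $B$. To see this, take a sufficiently fine invariant net in the boundary of the $\frac\kappa2$-neighborhood, and intersect the supporting half-spaces at its points. The family is locally finite, because each of these hyperplanes has distance $\frac\kappa2$ from $B$ and so has a nearest point projection to $B$ of uniformly bounded diameter.

A \emph{polyhedral core} is an invariant cocompact polyhedron $P$ which contains a smooth core. It is equivalent to the smooth cores. Indeed, choose smooth cores with $C'\subset\inte P$ and $P\subset\inte C''$. The gradient of the distance to $C'$ is continuous outside $C'$, and it is transverse to $\partial C''$ and to every face of $P$. Approximate it by a smooth invariant vector field. The flow identifies $C''\setminus\inte P$ with $\partial P\times[0,1]$, smoothly on each face. So $C''$ collapses equivariantly to $P$.

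Fix a polyhedral core $P\supset C$ for $G$.

\textbf{Step 2: convex sets.} Give $A$ its length metric, and choose $G$-maps $f:A\to P$ and $h:P\to A$. They are quasi-isometries, quasi-inverse to each other. The midpoints of the attached segments cut $A$ into closed pieces $A_v\supset C_v$.

Let $x\in P$ with $h(x)\notin A_v$. Let $m_1,\dots,m_r$ be the midpoints which separate $C_v$ from $h(x)$, listed in order starting from $C_v$. A geodesic from $m_1$ to $h(x)$ passes through all of them, and $j-1\leq d(m_1,m_j)$. By the stability of quasi-geodesics, $f(m_j)$ is uniformly close to the segment from $f(m_1)$ to $x$. So there are constants $\kappa,c>0$, independent of $v$, $x$ and $j$, with
\begin{equation}\label{e:morse}
d(x,f(m_j))\leq d(x,f(m_1))-2\kappa\,d(m_1,m_j)+c .
\end{equation}
Define
\[
\Phi_v(x)=\max_{1\leq j\leq r}\big\{d(x,f(m_j))+\kappa(j-1)\big\}.
\]
By \eqref{e:morse},
\begin{equation}\label{e:phi}
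d(x,f(m_1))\leq\Phi_v(x)\leq d(x,f(m_1))+c,
\end{equation}
and the terms with $d(m_1,m_j)>c/\kappa$ are smaller than the first term.

Fix $L>c/\kappa$ and put $N_v=\{x\in P:d(h(x),A_v)\leq L\}$. We take $L$ so large that $N_v$ contains $C_v$ and $f(A_v)$. Where $d(h(x),A_v)\geq L$, the list of those $m_j$ with $d(m_1,m_j)\leq c/\kappa$ is locally constant in $x$. So on that set $\Phi_v$ is locally a maximum of finitely many distance functions plus constants. In particular it is convex and $1$-Lipschitz along every geodesic segment in that set.

By \eqref{e:phi}, there is $R$ such that $\Phi_v(x)\leq R$ whenever $d(h(x),A_v)=L$. For $t\geq R$ put
\[
B_v(t)=N_v\cup\{x\in P\setminus N_v:\Phi_v(x)\leq t\}.
\]
This set is closed and $G_v$-invariant, and it is $G_v$-cocompact by \eqref{e:phi}.

It is also convex. Take a segment with endpoints in $B_v(t)$, and a component $J$ of its part outside $N_v$. The function $\Phi_v$ is convex on the closure of $J$ and is at most $t$ at both ends. So $J\subset B_v(t)$.

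In the same way, the Lipschitz bound shows that the $\kappa$-neighborhood of $B_v(R)$ in $P$ lies in $B_v(R+\kappa)$. Apply Step 1 to $B_v(R)$ and intersect the result with $P$. We obtain polyhedral cores $P_v$ for the groups $G_v$ with
\[
B_v(R)\subset P_v\subset B_v(R+\kappa),\qquad P_{gv}=gP_v .
\]
The family $\{P_v\}$ is locally finite, since $P_v$ is $G_v$-cocompact and there are two orbits of vertices.

\textbf{Step 3: subtrees.} We claim that for each $x\in P$, the finite set $\{v:x\in P_v\}$ is the vertex set of a non-empty subtree $T_x\subset T$.

Choose $v_0$ with $h(x)\in A_{v_0}$. Then $x\in P_{v_0}$. Suppose that $x\in P_v$ with $v\neq v_0$, and let $w$ be the neighbor of $v$ in the direction of $v_0$. It suffices to show that $x\in P_w$. This is clear if $x\in N_w$. Otherwise $x\notin N_v$ as well, and the list of midpoints for $w$ is $m_2,\dots,m_r$. Hence
\[
\Phi_w(x)\leq\Phi_v(x)-\kappa\leq R ,
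\]
and so $x\in B_w(R)\subset P_w$.

\textbf{Step 4: comparison.} Put
\[
Z=\{(x,y)\in P\times T:y\in T_x\}.
\]
This is a tree of spaces over $T$, with vertex spaces $P_v$ and edge spaces $P_v\cap P_w$. Each edge space is convex and contains the image under $f$ of the corresponding midpoint. It is compact, because bounded neighborhoods of $A_v$ and $A_w$ have bounded intersection. By Step 1 and \eqref{e:trees}, $Z\sim A$.

Triangulate $P$ equivariantly so that all the $P_v$ are subcomplexes. Over an open simplex $\sigma$, the projection $Z\to P$ is the product $\sigma\times T_\sigma\to\sigma$. The finite tree $T_\sigma$ collapses $G_\sigma$-equivariantly to a vertex. Filtering by the skeleta of $P$, we see that the projection has zero torsion. Thus $A\sim Z\sim P\sim C$.
\end{proof}

\subsection{Connected sums and the proof of Theorem \ref{t:kneser}}\label{s:sum}

\begin{proof}[Proof of Theorem \ref{t:kneser}]
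We may assume that both factors are non-trivial, and we keep the notation of Section \ref{s:torsion}. Put $M_i=\Omega(G_i)/G_i$. Since $\Lambda(G_i)\subset\Lambda$, Proposition \ref{p:klein} shows that $M_i$ has a conformal metric of positive scalar curvature. Let $k=\lfloor\dH(\Lambda)\rfloor+1$. The spines of the $C_v$ have dimension at most $k$. By Lemma \ref{l:fix}, so does $\Fix(g)$ for every $g\neq e$ of finite order.

\textbf{Step 1: the singular sets.} Every finite subgroup of $G$ lies in some $G_v$, and distinct vertex groups intersect trivially. So the singular set $\Sigma$ of $G$ in $\HH^{n+1}$ is the disjoint union of the singular sets $\Sigma_v$ of the groups $G_v$. At a point of $\Sigma_v$, the stabilizers in $G$ and in $G_v$ agree.

Let $g\in G_v\setminus\{e\}$ have finite order. Then $Z(g)\subset G_v$, because $v$ is the only vertex fixed by $g$. By Lemma \ref{l:fix}, the fixed points of $g$ in $\Omega(G_v)$ lie in $\Omega$. In particular, $M_1$ and $M_2$ have at most isolated singularities.

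\textbf{Step 2: embedding the cores disjointly.} Let $E$ be the abstract disjoint union of the $C_v$, and let $K\subset E$ be the union of their spines. The inclusions define a proper equivariant immersion $\iota:E\to\inte C$. By Step 1 it is injective on $E^{\sing}$. By cocompactness it is then injective on a closed invariant neighborhood $V$ of $E^{\sing}$.

The action on $E\setminus V$ is free, so ordinary transversality applies to equivariant perturbations of $\iota$ there. Let $\iota'$ be a generic small one, equal to $\iota$ on $V$. It is still an immersion. Let $x\in K\setminus V$. Since $2k<n+1$, we have $\iota'(x)\notin\Sigma$, and $\iota'(x)\neq\iota'(y)$ for all $y\in K\setminus Gx$. The first property gives $\iota'(x)\neq\iota'(gx)$ for $g\neq e$. Hence $\iota'$ is injective on $K$, and so it embeds an invariant neighborhood of $K$.

For large $t$, the sets $Y_v=\iota'(\psi_t(C_v))$ are therefore disjoint equivariant copies of the $C_v$ in $\inte C$. Their boundaries are connected, so the complement of $\Sigma\cup\bigcup_vY_v$ in $\inte C$ is connected. For one edge $vw$ of $T$, join $Y_v$ to $Y_w$ through this complement by an arc whose translates are disjoint. Attach thin $1$-handles along all the translates, and call the result $Y$.

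Then $Y$ is a tree of spaces over $T$. By \eqref{e:trees} and Proposition \ref{p:simple},
\begin{equation}\label{e:YC}
Y\sim A\sim C .
\end{equation}
The boundary $\partial Y$ is the connected sum of the $\partial Y_v$ along $T$. So it is simply connected, and $\partial Y/G=M_1\#M_2$.

\textbf{Step 3: the complement is a product.} Put $W=C\setminus\inte Y$. It is simply connected by van Kampen's theorem. Since $\iota'$ is an equivariant embedding on the union of the $\psi_t(C_v)$, and agrees with $\iota$ near $E^{\sing}$, we have
\[
\Sigma\setminus\inte Y=\bigsqcup_v\big(\Sigma_v\setminus\inte\psi_t(C_v)\big).
\]
By the collar property and Step 1, this set is a disjoint union of geodesic rays. Each has constant stabilizer and runs from $\partial Y$ to a point of $\Omega$. By convexity it crosses $\partial C$ exactly once. So $W^{\sing}$ consists of disjoint arcs from $\partial Y$ to $\partial C$. They are transverse to both hypersurfaces, because the stabilizers fix the unit normals.

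Choose invariant tubular neighborhoods $[0,1]\times D^n$ of these arcs, with linear actions of the stabilizers. Remove the open tubes to obtain $W_0$, and let $\partial_-W_0=W_0\cap\partial Y$ and $\partial_+W_0=W_0\cap\partial C$. These three manifolds are simply connected, since the arcs have codimension $n\geq3$. The group $G$ acts freely on them, and the side boundary of $W_0/G$ is a product.

The union of $Y$ with the tubes collapses equivariantly to $Y\cup C^{\sing}$. So, by excision, $C_*(W_0,\partial_-W_0)$ is acyclic and has the same torsion as $C_*(C,Y\cup C^{\sing})$. This torsion is zero by \eqref{e:YC}. By duality, $W_0/G$ is a relative $h$-cobordism. It has dimension $n+1\geq6$, so the product structure on its side extends to all of it. Putting the tubes back, we obtain $G$-equivariant diffeomorphisms
\[
\Omega\cong\partial C\cong\partial Y .
\]

\textbf{Step 4: the sum is conformal.} The belt sphere of the $1$-handle now cuts $M$ into two pieces. Their preimages in $\Omega$ have adjacent components with stabilizers $G_1$ and $G_2$. Each lift of the sphere has trivial stabilizer. By the smooth Schoenflies theorem for $n\geq5$, it cuts $\Sp^n$ into two smooth balls. By Lemma \ref{l:cap}, capping the two pieces gives $\Omega(G_1)/G_1$ and $\Omega(G_2)/G_2$.
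\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sum}]
A word hyperbolic group is virtually free if and only if its boundary is totally disconnected; see \cite[\S8]{KB}. So (b) and (c) are equivalent. If (a) holds, then $G$ is a free product of finitely many finite or virtually cyclic groups, which gives (b).

Assume (b) and (c). By Grushko's theorem and Theorem \ref{t:kneser}, we may assume that $G$ is not a non-trivial free product. It suffices to show that $G$ preserves a point or a line in $\HH^{n+1}$. For then $G$ is conjugate to a group of isometries of $\Sp^n$ or of $\Sp^{n-1}\times\R$, according as it is finite or infinite. We may also assume that $G$ is infinite and not cyclic.

By (c) and Lemma \ref{l:fix}, the fixed set of each non-trivial element of finite order is a point or a line. Two distinct such lines cannot meet, by Lemma \ref{l:axis} applied to the stabilizer of a common point. So every component of the singular set $\Sigma\subset\HH^{n+1}$ is a point or a line. For a non-trivial finite subgroup $F$, let $\sigma(F)$ be the component which contains its fixed set. Then $\sigma(F')=\sigma(F)$ whenever $\{e\}\neq F'\subset F$.

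A finitely generated virtually free group acts minimally, without inversions and with finite stabilizers, on a tree. No edge stabilizer is trivial, since $G$ is neither cyclic nor a non-trivial free product. So adjacent vertex stabilizers determine the same component of $\Sigma$. Hence all vertex stabilizers do, and this component is $G$-invariant.
\end{proof}

\section{Application to Gromov--Hausdorff limits}\label{s:limit}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Write the manifolds of the sequence as $M_i=\Omega(G_i)/G_i$. After passing to a subsequence, their orientations induce an orientation on the regular part of $M_\infty$. If $n$ is odd, there are then no non-trivial cones, so let $n$ be even.

Fix $x\in M_\infty$, and let $\R^n/\Gamma_1,\dots,\R^n/\Gamma_m$ be the cones at $x$. Choose $r_i\to0$ slowly. By smooth convergence away from a finite set, there are compact domains $W_i\subset M_i$, corresponding to the balls $B(x,r_i)$, with one boundary component for each cone. After scaling distances by $r_i^{-1}$, a neighborhood of the $j$-th component converges smoothly to $\mathcal A/\Gamma_j$.

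Fix a large $i$, and apply Lemmas \ref{l:neck} and \ref{l:cap} to each component of $W_i$. We obtain compact oriented Kleinian orbifolds $\Omega(H)/H$ with $H\subset G_i$. They satisfy
\[
\dH(\Lambda(H))\leq\dH(\Lambda(G_i))<\frac{n-2}2 .
\]
They are not flat, because $G_i$ has no parabolic elements. Their singular points correspond to the non-trivial groups $\Gamma_j$, and all the links have their orientations reversed. Theorem \ref{t:pairs} gives the pairing.

If $M_\infty$ is an orbifold, each tangent cone consists of a single cone, which must then be trivial.
\end{proof}

\section{Appendix}
\subsection{Finite groups with isolated fixed points}

The following fact about linear actions is known; see \cite{CTZ} for $n=4$, and \cite{Edm} for related results on topological actions. We include a proof.

\begin{lemma}\label{l:axis}
Let $n\geq3$, and let $F\subset\mathrm O(n+1)$ be a finite group in which every non-trivial element has a fixed space of dimension at most one. Then at most one line occurs as such a fixed space.
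\end{lemma}

\begin{proof}
Call these lines axes. An involution with an axis is the negative of a reflection. The product of two different ones would fix a subspace of dimension $n-1\geq2$. So at most one involution has an axis.

If $n$ is odd, the pointwise stabilizer of an axis acts freely on the even-dimensional sphere $\Sp^{n-1}$. It therefore has order two, and we are done.

Let $n$ be even. The elements with an axis are exactly the non-trivial elements of $F^+=F\cap\mathrm{SO}(n+1)$, and we may assume $F^+\neq\{e\}$. Call the unit vectors on the axes poles. Let $n_1,\dots,n_r\geq2$ be the orders of the stabilizers for the $F^+$-orbits of poles. As for subgroups of $\mathrm{SO}(3)$, counting the pairs of a non-trivial element and one of its poles gives
\[
2-\frac2{|F^+|}=\sum_{j=1}^r\Big(1-\frac1{n_j}\Big).
\]
Hence $r=2$ or $r=3$. If $r=2$, then $n_1=n_2=|F^+|$, and there is only one axis.

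If $r=3$, then some $n_j$ equals $2$. The $|F^+|/2$ poles in that orbit all lie on the axis of the unique involution of $F^+$, so $|F^+|\leq4$. The equation then forces $|F^+|=4$ and $n_1=n_2=n_3=2$. This gives three involutions with different axes, which is a contradiction.
\end{proof}

\end{document}
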